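\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\oP}{{\mathbb P}}
\newcommand{\oR}{{\mathbb R}}
\newcommand{\oZ}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pp}{\operatorname{pp}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
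\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A complete metric for hyperbolic monopoles]{A complete metric on moduli spaces of hyperbolic monopoles and its Euclidean limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of framed hyperbolic $SU(2)$-monopoles of any charge and any positive mass is pluricomplex at every point. It carries a natural complete Riemannian metric, which is Hermitian for each of the complex structures. After rescaling, these metrics converge to the hyperk\"ahler metric of Euclidean monopoles as the mass tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $M_k$ of framed $SU(2)$-monopoles of charge $k$ on $\oR^3$ has a complete hyperk\"ahler metric \cite{AH}. On the moduli space $M_{k,m}$ of hyperbolic monopoles of mass $m$ the usual $L^2$-integral diverges, and it is an old problem to find the geometry which replaces it. Bielawski and Schwachh\"ofer \cite{BS1} proposed {\em pluricomplex geometry}, in which a $2$-sphere of complex structures survives but the quaternionic relations do not. In \cite{BS2} they assembled $M_k$ and the spaces $M_{k,1/t}$, $t>0$, into a family $\sM_k$, and showed that some neighbourhood of $M_k$ in $\sM_k$ is a strongly integrable pluricomplex deformation. They left open whether this is true of the whole family. The question is whether the normal bundle $N$ of every lifted spectral curve $S$ satisfies $H^\ast(S,N(-2,0))=0$.

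We answer this question, and show that the metric and its completeness survive the deformation as well. The following statements hold for every $k\geq 1$ and every real $m>0$, with no smoothness assumption on spectral curves.
\begin{itemize}
\item The whole of $M_{k,m}$ is a strongly integrable pluricomplex manifold (Theorem \ref{pluri}).
\item $M_{k,m}$ has a natural complete Riemannian metric $g$. It is Hermitian for all the complex structures, and invariant under $PSL(2,\cx)$ and under changes of framing (Theorems \ref{metric} and \ref{complete}).
\item The whole of $\sM_k\to[0,\infty)$ is a strongly integrable pluricomplex deformation. The metrics $mg$ extend analytically to $t=1/m=0$, where they give the hyperk\"ahler metric of $M_k$, up to a constant factor (Theorem \ref{limit}).
\end{itemize}
The source of these results is one inequality, Theorem \ref{ineq}. A nonzero section $v$ of $N(-1,0)$ and its conjugate $v^\ast$ determine a polynomial $-v\wedge v^\ast$, and the inequality says in particular that this polynomial is positive on the sphere at infinity. We prove it by finding a superharmonic function on $\oR^4$ whose values on a plane are the difference of the two sides.

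Let us indicate how this relates to earlier work. The description of $M_{k,m}$ by lifted spectral curves is due to Nash \cite{Nash}. He proved the vanishing of $H^\ast(S,N(-1,-1))$ and introduced skew forms on sections of $N(-1,0)$ and $N(0,-1)$. Our $g$ is the bilinear form built from these; what is new is that it exists everywhere and is real, positive and complete. The pluricomplex structure was obtained on an open dense subset in \cite{BS1}, and Figueroa-O'Farrill and Gharamti \cite{FG} arrived at pluricomplex geometry through supersymmetry. For $2m\in\oZ$, Franchetti and Harland \cite{FH1} constructed an almost pluricomplex structure and a finite $L^2$ bilinear form, leaving integrability and nondegeneracy open. Their form is not real already in charge $2$ \cite{FH2}; see Remark \ref{FH}. Riemannian metrics of a different origin include the boundary metric of Braam and Austin \cite{BA}, and Hitchin's Einstein metrics for centred $2$-monopoles \cite{Hit3}. The Euclidean limit of the monopoles themselves was studied in \cite{A,JN}. As for the method, proving vanishing on a spectral curve by passing to a field equation goes back to Hitchin \cite{Hit2} and is used in \cite{Nash}, and our identity \eqref{laplace} is a twistorial relative of the formula for products of instanton zero modes in \cite{Osb}.

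\section{Spectral data}

\subsection{The minitwistor space}
Let $\zeta=(\zeta_0,\zeta_1)$ and $\mu=(\mu_0,\mu_1)$ be homogeneous coordinates on $\oP^1\times\oP^1$, and let $\ol\Delta=\{([p],[\bar p]);\,p\in\cx^2-0\}$. The space of oriented geodesics in the hyperbolic space $H^3$ of curvature $-1$ is $Q=\oP^1\times\oP^1-\ol\Delta$. The affine coordinates used in \cite{BS2} are $\zeta_1/\zeta_0$ and $\eta=-\mu_0/\mu_1$. We view $Q$ as a quotient of
$$\tilde Q=\{(\zeta,\mu)\in\cx^2\times\cx^2;\ \re(\zeta_0\bar\mu_1-\zeta_1\bar\mu_0)>0\}.$$
For real $c,d$ with $c+d\in\oZ$, a local section of the line bundle $\sO(c,d)$ on $Q$ is a holomorphic function $f$ on the corresponding part of $\tilde Q$, which is homogeneous of degree $c+d$ and satisfies $f(\zeta,r\mu)=r^df(\zeta,\mu)$ for $r>0$. The real structure of $Q$ acts on sections by
$$f^\ast(\zeta,\mu)=\ol{f(-\bar\mu,\bar\zeta)}.$$
Thus $f^\ast$ is a section of $\sO(d,c)$ and $f^{\ast\ast}=(-1)^{c+d}f$. Note that $\zeta_A^\ast=-\mu_A$ and $\mu_A^\ast=\zeta_A$.

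For $z,s\in\cx$ and $\pi\in\cx^2$ put
$$\iota_{z,s}(\pi)=\bigl((\pi_0,\,z\pi_0-\bar s\pi_1),\,(\pi_1,\,s\pi_0+\bar z\pi_1)\bigr).$$
This identifies $\Omega\times(\cx^2-0)$ with $\tilde Q$, where $\Omega=\{(z,s);\,\re s>0\}\subset\oR^4$. Write $s=ye^{i\theta}$. Then $\iota_{z,s}$ parameterises the curve $P_x\subset Q$ of geodesics through the point $x=(z,y)$ of the upper half-space. An element $\gamma\in SL(2,\cx)$ acts on $\tilde Q$ by $(\gamma\zeta,\bar\gamma\mu)$. This action commutes with the real structure, and permutes the maps $y^{-1/2}\iota_{z,y}$ up to the action of $SU(2)$ on $\pi$.

We usually identify a section $f$ of $\sO(c,d)$ with the function $f(z,s,\lambda)=f(\iota_{z,s}(1,\lambda))$. The Cauchy--Riemann equations then say that $f$ is holomorphic in $\lambda$ and is annihilated by $\partial_{\bar s}+\lambda\partial_z$ and $\partial_{\bar z}-\lambda\partial_s$. Moreover
\begin{align}
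f(z,ye^{i\theta},e^{i\theta}\lambda)&=e^{id\theta}f(z,y,\lambda),\label{theta}\\
f^\ast(z,s,\lambda)&=(-\lambda)^{c+d}\,\ol{f(z,s,-1/\bar\lambda)}.\label{star}
\end{align}

\begin{lemma}\label{nosections}
$H^0(Q,\sO(c,d))=0$ if $c<0$ or $d<0$.
\end{lemma}
\begin{proof}
We may assume that $d<0$. If $f$ is a section, then $f\circ\iota_{0,y}$ is a homogeneous polynomial of degree $c+d$ (zero if $c+d<0$). Its coefficient of $\pi_0^{c+d}$ is $y^df((1,0),(0,1))$. For $|\kappa|=1$ its value at $(y\kappa,1)$ is $y^cf((\kappa,-1),(1,y^2\kappa))=O(y^c)$ as $y\to0$. By Cauchy's inequality the coefficient is $O(y^{-d})$, so $f((1,0),(0,1))=0$. Since $SL(2,\cx)$ is transitive on $Q$, $f=0$.
\end{proof}

\subsection{Monopoles}
Fix $k\geq1$ and $m>0$, and put
$$n=2m+k,\quad \epsilon=(-1)^{k-1},\quad \sA=\sO(-m,m+k),\quad \sB=\sO(m+k,-m).$$

\begin{definition}
A {\em spectral datum} is a pair $(S,\xi)$, where $S$ is the divisor of a polynomial $\psi$ of bidegree $(k,k)$ with $\psi(p,\bar p)>0$ for $p\neq0$, and $\xi\in H^0(S,\sO(n,-n))$ satisfies $\xi\xi^\ast=\epsilon$. It is {\em regular} if the rank $2$ bundle
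\begin{equation}\label{E}
\sE=\{(a,b)\in\sA\oplus\sB;\ b=\xi a\text{ on }S\}
\end{equation}
is trivial on every $P_x$.
\end{definition}

The curve $S$ may be reducible or nonreduced, and equations on $S$ are meant scheme-theoretically. Local extensions of $\xi$ to $Q$ are again denoted by $\xi$, so that $\sE$ has local frames $(1,\xi),(\psi,0)$. We have $\psi^\ast=(-1)^k\psi$, and $\sE$ has compatible symplectic and quaternionic structures
$$(a,b)\wedge(a',b')=(ab'-a'b)/\psi,\qquad (a,b)^\ast=(\epsilon b^\ast,a^\ast).$$

By \cite{A,MS}, the twistor bundle of a monopole of charge $k$ and mass $m$ is trivial on each $P_x$ and has the quotients $\sA$ and $\sB$. These are exchanged by the quaternionic structure and coincide along the spectral curve. Hence the bundle comes from a regular spectral datum. The section $\xi$ is determined up to a constant of modulus one, whose choice is the framing. Following the approach of \cite{Nash,BS1,BS2}, we take $M_{k,m}$ to be the set of regular spectral data.

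The monopole is recovered by the Hitchin--Ward construction \cite{Hit1,A,MS}, which we use in the following form. The spaces $E_x=H^0(P_x,\sE)$ form a bundle $E$ on $H^3$, with the definite Hermitian form $|e|^2=e\wedge e^\ast$. The pullback of $E$ to $\Omega$ has a $\theta$-independent $SU(2)$-connection $\nabla=d+A+\Phi\,d\theta$, such that local holomorphic sections of $\sE(c,d)$, viewed as sections of $E$ depending on $\lambda$, are annihilated by the commuting operators
\begin{equation}\label{lax}
D_1=\nabla_{\bar s}+\lambda\nabla_z,\qquad D_2=\nabla_{\bar z}-\lambda\nabla_s.
\end{equation}
The pair $(A,\Phi)$ solves the Bogomolny equations on $H^3$. We shall derive its boundary behaviour, and the sign of $e\wedge e^\ast$, in Section \ref{infinity}.

\subsection{The normal bundle}
Let $Z$ be the total space of $\sO(n,-n)$ without the zero section, with fibre coordinate $\chi$ and real structure $\tau:\chi\mapsto\epsilon/\chi^\ast$. The graph of $\xi$ is a $\tau$-invariant lift of $S$ to $Z$, and we topologise spectral data as points of the Douady space of $Z$. Thus convergence means convergence of $\psi$, up to scale, and of suitable local extensions of $\xi$.

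The graph is cut out locally by $\psi$ and $\log(\chi/\xi)$, so its normal sheaf $N$ is a rank $2$ bundle on $S$. Applying a local section $v$ of $N(c,d)$ to these two equations gives its {\em components} $u\in\sO_S(k+c,k+d)$ and $h\in\sO_S(c,d)$. If the extension $\xi$ is replaced by $\xi(1+f\psi)$, then $h$ is replaced by $h-fu$. Hence there are an exact sequence and a skew pairing
\begin{equation}\label{N}
0\to\sO_S\to N\to\sO_S(k,k)\to0,\qquad v\wedge v'=uh'-u'h.
\end{equation}
The involution $\tau$ takes $v$ to the section $v^\ast$ of $N(d,c)$ whose components, relative to the extension $\epsilon/\xi^\ast$, are $(-1)^ku^\ast$ and $-h^\ast$.

In bidegrees $(k-1,k)$, $(k,k-1)$, $(k-1,k-1)$ and $(k-2,k-2)$, every section over $S$ extends to a unique polynomial, because $\sO(-1,0)$, $\sO(0,-1)$, $\sO(-1,-1)$ and $\sO(-2,-2)$ have no $H^0$ or $H^1$ on $\oP^1\times\oP^1$. We identify such sections with their extensions. In particular, any $v\in H^0(S,N(-1,0))$ defines two rational functions on $\cx^2\times\cx^2$,
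$$\varphi=\frac u\psi\qquad\text{and}\qquad \frac{v\wedge v^\ast}{\psi},$$
neither of which depends on the scale of $\psi$.

\section{Behaviour of monopoles at infinity}\label{infinity}

\subsection{A frame near the boundary}\label{frame}
Let $(S,\xi)$ be any spectral datum. We let $z$ range over a compact set, take $s=y>0$ small, and write
$$p=(1,z),\quad\rho=\psi(p,\bar p)^{1/2},\quad U_0=\{|\lambda|\leq2\},\quad U_\infty=\{|\lambda|\geq1/2\}\subset\oP^1.$$
Since $\psi\circ\iota_{z,0}=\rho^2\pi_0^k\pi_1^k$, there is a factorisation $\psi\circ\iota_{z,y}=\psi_0\psi_\infty$ into forms of degree $k$, which are real-analytic in $(z,y)$ and reduce to $\rho\pi_1^k$ and $\rho\pi_0^k$, respectively, at $y=0$.

To study the zeros of $\psi_0$, put $\lambda=y\kappa$. A section of $\sO(c,d)$ satisfies
\begin{equation}\label{zoom}
f(z,y,y\kappa)=y^df\bigl((1,z-y^2\kappa),(\kappa,1+\bar z\kappa)\bigr).
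\end{equation}
At $y=0$ the argument on the right parameterises $Q\cap\{[\zeta]=[p]\}$, which meets $S$ in $k$ points. Hence the zeros of $\psi_0$ converge in the $\kappa$-plane. Locally in $z$, we can enclose them in fixed small discs on which the local extensions we need are defined.

Say that a function on these discs, with poles only at the zeros of $\psi_0$, has {\em order $l$} if near the boundary circles it is $y^l$ times a function which is real-analytic in $(z,y,\kappa)$ up to $y=0$. By \eqref{zoom}, a local section of $\sO(c,d)$ with poles along $S$ has order $d$. Also $\psi_\infty/\psi_0=\psi_\infty^2/\psi$ has order $-k$. The sum of the principal parts of $f$ is
$$(\pp f)(\lambda)=\frac1{2\pi i}\oint\frac{f(z,y,y\kappa)\,y\,d\kappa}{\lambda-y\kappa}.$$
Therefore
\begin{equation}\label{order}
\text{if $f$ has order $l$, then so has $\pp f$, and $\pp f=O(y^{l+1})$ on $U_0\cap U_\infty$.}
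\end{equation}
This estimate persists after applying $y\partial_y$, $\partial_z$ or $\partial_{\bar z}$. The same holds at the zeros of $\psi_\infty$, where we use $\pi=(y\kappa,1)$, and a section of $\sO(c,d)$ has order $c$.

\begin{lemma}\label{Y}
For small $y$, the bundle $\sE|_{P_{(z,y)}}$ has a global frame, given by the columns of a matrix $Y$ with
$$Y=\diag(\psi_0,\psi_\infty)\bigl(1+O(y^{2m+1})\bigr)\quad\text{on }U_0\cap U_\infty.$$
The error estimate persists after applying $y\partial_y$, $\partial_z$ or $\partial_{\bar z}$. The bound required of $y$ is locally uniform in $(S,\xi,m)$.
\end{lemma}
\begin{proof}
Let $\alpha=\pp(\xi^{-1}\psi_\infty/\psi_0)$, taken at the zeros of $\psi_0$, and $\beta=\pp(\xi\psi_0/\psi_\infty)$, taken at those of $\psi_\infty$. Both have order $n-k=2m$. By \eqref{E}, the matrices
$$T_0=\begin{pmatrix}\psi_0&0\\0&\psi_\infty\end{pmatrix}\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad
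T_\infty=\begin{pmatrix}\psi_0&0\\0&\psi_\infty\end{pmatrix}\begin{pmatrix}1&0\\\beta&1\end{pmatrix}$$
have columns in $\sE$. Their determinant is $\psi$, so they are frames over $U_0$ and $U_\infty$. By \eqref{order}, $T_\infty^{-1}T_0=1+O(y^{2m+1})$, locally uniformly in the data. The Birkhoff factorisation exists and is analytic near the identity. It gives $T_\infty^{-1}T_0=B_\infty B_0^{-1}$, where $B_0,B_\infty=1+O(y^{2m+1})$ are holomorphic on $U_0,U_\infty$. Put $Y=T_0B_0=T_\infty B_\infty$.
\end{proof}

Every point of the sphere at infinity can be rotated to $z=0$, so $\sE$ is trivial on $P_x$ for $x$ outside a compact set, which is locally independent of the data. Together with semicontinuity on that compact set, this shows that {\em regularity is an open condition on $(S,\xi,m)$}.

\subsection{An a priori bound}
The following estimate will be needed for completeness. Its point is that the right-hand sides do not involve $\xi$.

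\begin{proposition}\label{bound}
Let $(S,\xi)$ be regular, $x=(z,y)\in H^3$ and $e=(a,b)\in E_x$. Then, at every point $(\zeta,\mu)=\iota_{z,y}(\pi)$,
\begin{equation}\label{ab}
|a(\zeta,\mu)|^2\leq\psi(\bar\mu,\mu)\,|e|^2,\qquad |b(\zeta,\mu)|^2\leq\psi(\zeta,\bar\zeta)\,|e|^2.
\end{equation}
\end{proposition}
\begin{proof}
As $y\to0$, the polynomial matrix $Y$ tends to $\rho\diag(\pi_1^k,\pi_0^k)$. Since $e\wedge e^\ast=(aa^\ast-\epsilon bb^\ast)/\psi$, the frame $Y$ is orthonormal in the limit. In particular $e\wedge e^\ast$ is positive definite.

Use $Y$ as a gauge for $E$, pulled back to $\Omega$. By \eqref{theta}, near $|\lambda|=1$ we have
$$Y(z,s,\lambda)=\rho\diag(e^{im\theta}\lambda^k,e^{-im\theta})\bigl(1+O(y)\bigr),$$
and the error stays $O(y)$ under $y\partial_y$, $\partial_\theta$, $\partial_z$, $\partial_{\bar z}$. By \eqref{lax}, the connection form $\Gamma$ of $\nabla$ satisfies
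$$\Gamma_{\bar s}+\lambda\Gamma_z=Y^{-1}(\partial_{\bar s}+\lambda\partial_z)Y,\qquad \Gamma_{\bar z}-\lambda\Gamma_s=Y^{-1}(\partial_{\bar z}-\lambda\partial_s)Y.$$
Put $\Lambda=\diag(1,-1)$. As $2s\partial_s=y\partial_y-i\partial_\theta$, we obtain $s\Gamma_s=\frac m2\Lambda+O(y)$ and $\bar s\Gamma_{\bar s}=-\frac m2\Lambda+O(y)$. Hence
$$\Phi=i(s\Gamma_s-\bar s\Gamma_{\bar s})=im\Lambda+O(y).$$
So the operator norm $\|\Phi\|$ tends to $m$ at infinity. The Bogomolny equations make $\|\Phi\|^2$ subharmonic, and therefore $\|\Phi\|\leq m$ on $H^3$.

The point $\pi=(0,1)$ represents the vertical geodesic over $z$, for every $y$. The fibre of $\sE$ at this geodesic is thus identified with each $E_{(z,y)}$, and by \eqref{lax} its elements satisfy $y\nabla_ye=i\Phi e$. Consider the functional $\ell(e)=a((0,-1),(1,\bar z))$ on this fibre. Its norm at $(z,y)$ satisfies $y\partial_y\log\|\ell\|\leq m$. Consequently the functional $e\mapsto a(\iota_{z,y}(0,1))=y^{-m}\ell(e)$ has norm nonincreasing in $y$. The limit of this norm as $y\to0$ is $\rho$. This proves the first inequality for $\pi=(0,1)$. It follows for all $\pi$ by homogeneity and $SL(2,\cx)$-equivariance. The second inequality is the first one for $e^\ast$.
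\end{proof}

\begin{remark}
The formula for $\Gamma$ also shows that, in the gauge $Y$, the pair $(A,\Phi)$ differs by $O(y^{2m+1})$, in the hyperbolic norm, from the abelian solution given by $\diag(\psi_0,\psi_\infty)$. The latter is smooth up to the boundary.
\end{remark}

\section{Positivity of the normal bundle}

\subsection{Principal parts}
Let $v$ be a global section of $N(-1,0)$ or $N(0,-1)$, with components $u,h$, and let $\varphi=u/\psi$. Near a point of $S$, extend $\xi$ and $h$ to $Q$ and put
$$\Theta^+(v)=\begin{pmatrix}\varphi/2&\xi^{-1}(h-\varphi)\\0&-\varphi/2\end{pmatrix},\qquad
\Theta^-(v)=\begin{pmatrix}-\varphi/2&0\\-\xi(h+\varphi)&\varphi/2\end{pmatrix}.$$
Away from $S$ put $\Theta^\pm=\pm\varphi\Lambda/2$. (These matrices arise by differentiating triangular frames of $\sE$ in the direction of $v$.) They act on $\sA\oplus\sB$, and we regard them as local meromorphic endomorphisms of $\sE$, twisted by $\sO(-1,0)$ or $\sO(0,-1)$. Such a matrix is called {\em holomorphic} if it preserves $\sE$. The conjugate of an endomorphism is defined by $\Theta^\ast e^\ast=(\Theta e)^\ast$.

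\begin{lemma}\label{Theta}
\begin{itemize}
\item[(i)] Two local choices of $\Theta^+$ (resp.\ $\Theta^-$) differ by a holomorphic, strictly upper (resp.\ lower) triangular matrix.
\item[(ii)] $\Theta^+-\Theta^-$ is holomorphic. If $\Theta^+(v)$ is everywhere holomorphic, then $v=0$.
\item[(iii)] $\Theta^+(v)^\ast$ is a choice of $\Theta^-(v^\ast)$.
\item[(iv)] $\tr\bigl(\Theta^+(v)(\Theta^-(v')-\Theta^+(v'))\bigr)-(v\wedge v')/\psi$ is holomorphic.
\end{itemize}
\end{lemma}
\begin{proof}
Replacing $(\xi,h)$ by $(\xi(1+f\psi),\,h-fu+f'\psi)$ changes the off-diagonal entries by multiples of $\psi$. This gives (i), since $\psi(\sA\oplus\sB)\subset\sE$.

The matrix $\Theta^+-\Theta^-$ sends the frame $(1,\xi),(\psi,0)$ to $(h,\xi h),(u,\xi(u+\psi h))$, which lie in $\sE$. The matrix $\Theta^+$ sends $(1,\xi)$ to $(h-\varphi/2,-\xi\varphi/2)$, which lies in $\sE$ only if $u$ and $h$ vanish on $S$. This gives (ii).

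Part (iii) follows from the definition of $v^\ast$ and the formula
$$\begin{pmatrix}f_{11}&f_{12}\\f_{21}&f_{22}\end{pmatrix}^{\!\ast}=\begin{pmatrix}f_{22}^\ast&\epsilon f_{21}^\ast\\\epsilon f_{12}^\ast&f_{11}^\ast\end{pmatrix}.$$
Finally, with a common extension of $\xi$, the trace in (iv) equals $\varphi h'-\varphi'h-hh'$. By (i) and (ii), other choices alter it by a holomorphic function.
\end{proof}

\subsection{A superharmonic function}
From now on $(S,\xi)$ is regular and $v\in H^0(S,N(-1,0))$. Write $\Theta_1^\pm=\Theta^\pm(v)$ and $\Theta_2^\pm=\Theta^\pm(v^\ast)$. On a curve $P_x$ not contained in $S$, they are local meromorphic sections of $\mathfrak{sl}(E_x)\otimes\sO(-1)$. This bundle has no cohomology. Hence there are unique global meromorphic sections $W_1,W_2$ on $P_x$ such that $W_j-\Theta_j^\pm$ is holomorphic. Define
\begin{equation}\label{F}
F=\sum_{P_x\cap S}\Res\,\tr\bigl(\Theta_1^+(W_2-\Theta_2^+)\bigr)\,d\lambda.
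\end{equation}
By Lemma \ref{Theta}(i), the principal parts of the trace do not depend on local choices. The trace is a section of $\sO(-1,-1)$ along $P_x$, so $F$ is independent of $\theta$, by \eqref{theta}. We view it as a function of $x$, and also as a function on $\oR^4-\{s=0\}$ invariant under rotations of $s$. Using $y^{-1/2}\iota_{z,y}$ in place of $\iota_{z,y}$ gives $yF$, so the construction of $yF$ is $SL(2,\cx)$-equivariant.

\begin{lemma}\label{super}
$F$ extends smoothly to $\oR^4-\{s=0\}$ and is superharmonic for the flat metric. It is harmonic only if $v=0$.
\end{lemma}
\begin{proof}
There may be finitely many $x$ with $P_x\subset S$, and we deal with them first. Choose $\Theta^+_{j,\alpha}$ on the sets of an open cover of $Q$, and let $C_{j,\alpha\beta}=\Theta^+_{j,\alpha}-\Theta^+_{j,\beta}$. The holomorphic cochain $R_{j,\alpha}=W_j-\Theta^+_{j,\alpha}$ is the unique solution of $R_{j,\beta}-R_{j,\alpha}=C_{j,\alpha\beta}$ on $P_x$. As $C_{j,\alpha\beta}$ is holomorphic, this solution exists and is smooth for all $x$. As $C_{2,\alpha\beta}$ is strictly upper triangular,
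$$\tr(\Theta^+_{1,\alpha}R_{2,\alpha})-\tr(\Theta^+_{1,\beta}R_{2,\beta})=\tr(C_{1,\alpha\beta}R_{2,\alpha}).$$
So $F(x)$ is the class in $H^1(P_x,\sO(-2))\simeq\cx$ of the holomorphic cocycle on the right, and this is smooth for all $x$.

We compute the Laplacian on the dense open set where $\lambda=\infty$ is not a point of $S$. There $W_j$ is a rational function of $\lambda$ vanishing at infinity. Since $D_A\Theta_j^+=0$, the sections
$$\nu_A=D_AW_1,\qquad\nu_A'=D_AW_2\qquad(A=1,2)$$
have no poles. They are bounded in $\lambda$, hence independent of $\lambda$.

Let $G=F/\lambda+O(\lambda^{-2})$ be the sum of the principal parts of the trace in \eqref{F}. Then $D_AG$ has the same principal parts as $\tr(\Theta_1^+\nu_A')$, and so as $\tr(W_1\nu'_A)$. Comparing the values at $\lambda=\infty$ gives
$$D_1G=\partial_zF+\tr(W_1\nu_1'),\qquad D_2G=-\partial_sF+\tr(W_1\nu_2').$$
Now $[D_1,D_2]=0$ implies $D_2\nu_1'=D_1\nu_2'$, and then
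$$0=D_2D_1G-D_1D_2G=(\partial_z\partial_{\bar z}+\partial_s\partial_{\bar s})F+\tr(\nu_2\nu_1'-\nu_1\nu_2').$$

On $\mathfrak{sl}(E_x)$, conjugation by the quaternionic structure is minus the Hermitian adjoint. Therefore Lemma \ref{Theta}(iii) and \eqref{star} give $W_2(\lambda)=\lambda^{-1}W_1(-1/\bar\lambda)^\dagger$. As $\nabla$ is unitary, it follows that $\nu_1'=\nu_2^\dagger$ and $\nu_2'=-\nu_1^\dagger$. Hence
\begin{equation}\label{laplace}
(\partial_z\partial_{\bar z}+\partial_s\partial_{\bar s})F=-\tr(\nu_1\nu_1^\dagger+\nu_2\nu_2^\dagger)\leq0.
\end{equation}

Suppose that $F$ is harmonic. Then $D_AR_{1,\alpha}=0$, so $R_{1,\alpha}$ is holomorphic on its domain in $\tilde Q$. It is homogeneous of degree $-1$ and satisfies \eqref{theta} with $d=0$. Thus $W_1$ is a global meromorphic section of $(\End\sE)(-1,0)$ on $Q$, with $W_1-\Theta_1^\pm$ holomorphic.

The entries of a holomorphic endomorphism of $\sE$ have at most simple poles along $S$. Comparing $W_1$ with $\Theta_1^+$ and with $\Theta_1^-$, we see that the lower and upper off-diagonal entries of $\psi W_1$ are holomorphic sections of $\sO(n+k-1,-2m)$ and $\sO(-2m-1,n+k)$. Since $m>0$, they vanish by Lemma \ref{nosections}. So $W_1=f\Lambda$. The determinants of $W_1-\Theta_1^\pm$ are $-(f\mp\varphi/2)^2$, and they are holomorphic. Hence $f$ is a holomorphic section of $\sO(-1,0)$, and $f=0$. Then $\Theta_1^+$ is holomorphic, and $v=0$.
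\end{proof}

\subsection{Boundary values}
\begin{lemma}\label{boundary}
Let $p=(1,z)$. Locally uniformly in $z$,
$$\lim_{y\to0}F(z,y)=-\frac{v\wedge v^\ast}{\psi}(p,\bar p)-|\varphi(p,\bar p)|^2.$$
\end{lemma}
\begin{proof}
We use the notation of \S\ref{frame}. Let $\varphi_1=\varphi$ and $\varphi_2=\varphi^\ast$, and let $h_1,h_2$ be the second components of $v,v^\ast$. In the frame $T_0$,
$$T_0^{-1}\Theta_j^+T_0=\begin{pmatrix}\varphi_j/2&f_j\\0&-\varphi_j/2\end{pmatrix},\qquad f_j=\xi^{-1}(h_j-\varphi_j)\frac{\psi_\infty}{\psi_0}+\alpha\varphi_j.$$
Here $f_1$ has order $2m$ and $f_2$ has order $2m-1$. Replacing $f_j$ by $\pp f_j$ gives a meromorphic endomorphism $\Xi_j^+$ defined on all of $U_0$, which differs from $\Theta_j^+$ by a holomorphic strictly upper triangular one. In the same way, $\Theta_j^-$ and $T_\infty$ give $\Xi_j^-$ on $U_\infty$. By \eqref{order} and the proof of Lemma \ref{Y}, in the frame $Y$ we have
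\begin{equation}\label{Xi}
\Xi_j^\pm=\pm\tfrac12\varphi_j\Lambda+O(y^{2m})\quad\text{on }U_0\cap U_\infty.
\end{equation}

Put $R^\pm=W_2-\Xi_2^\pm$. Then $R^+$ is holomorphic on $U_0$, while $R^-$ is holomorphic on $U_\infty$ and vanishes at $\lambda=\infty$. In $U_0$, the trace in \eqref{F} has the same principal parts as $\tr(\Xi_1^+R^+)$. In $U_\infty$, by Lemma \ref{Theta}, it has the same principal parts as $\tr(\Xi_1^-R^-)+(v\wedge v^\ast)/\psi$. Therefore
$$F=\frac1{2\pi i}\oint_{|\lambda|=1}\Bigl(\tr(\Xi_1^+R^+)-\tr(\Xi_1^-R^-)-\frac{v\wedge v^\ast}\psi\Bigr)d\lambda.$$

As $y\to0$, $\iota_{z,y}(1,\lambda)$ tends to $(p,\lambda\bar p)$. With $\varphi_0=\varphi(p,\bar p)$, this gives on the annulus
$$\varphi_1\to\varphi_0,\qquad\varphi_2\to-\lambda^{-1}\bar\varphi_0,\qquad\frac{v\wedge v^\ast}\psi\to\lambda^{-1}\frac{v\wedge v^\ast}\psi(p,\bar p).$$
By \eqref{Xi}, $R^+-R^-=\Xi_2^--\Xi_2^+\to\lambda^{-1}\bar\varphi_0\Lambda$. Splitting the Laurent series, we get $R^+\to0$ and $R^-\to-\lambda^{-1}\bar\varphi_0\Lambda$ on the unit circle. So the first trace in the integral tends to $0$ and the second to $\lambda^{-1}|\varphi_0|^2$.
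\end{proof}

We can now prove the main inequality.

\begin{theorem}\label{ineq}
Let $(S,\xi)\in M_{k,m}$ and let $v\in H^0(S,N(-1,0))$ be nonzero, with first component $u$. Then, for every $p\in\cx^2-0$,
\begin{equation}\label{main}
-\frac{v\wedge v^\ast}{\psi}(p,\bar p)>\Bigl|\frac u\psi(p,\bar p)\Bigr|^2.
\end{equation}
\end{theorem}
\begin{proof}
By Lemma \ref{boundary}, $F$ extends continuously to $\oR^4$. Applying the same lemma after rotations about $(0,1)\in H^3$ shows that $yF=O(e^{-r})$ on $H^3$, where $r$ is the distance from $(0,1)$. Since $2y\cosh r=1+|z|^2+y^2$, the function $F$ tends to zero at infinity in $\oR^4$.

The plane $\{s=0\}$ is a closed polar set, because $-\log|s|$ is superharmonic. Such sets are removable for bounded superharmonic functions \cite[\S5.2]{AG}. By Lemma \ref{super}, $F$ is therefore superharmonic on all of $\oR^4$, and it is not identically zero. The strong minimum principle shows that $F>0$ everywhere, in particular on $\{s=0\}$. This is \eqref{main} for $p=(1,z)$, and the general case follows by $SL(2,\cx)$-equivariance.
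\end{proof}

\begin{remark}\label{one}
Let $k=1$, $\psi=\zeta_0\mu_0+\zeta_1\mu_1$ and $\xi=(\zeta_0/\mu_1)^n$. The normal field induced by $\partial/\partial\zeta_0$ has $u=\mu_0$, $h=-n/\zeta_0$ and $v\wedge v^\ast=-n$. At $p=(1,0)$ the inequality reads $2m+1>1$, and it becomes an equality at $m=0$.
\end{remark}

\section{Geometry of hyperbolic monopoles}

\subsection{The pluricomplex structure}
We use the following result \cite[\S\S2--3 and Theorem 6.6]{BS1}. Consider the $\tau$-invariant curves in $Z$ which project isomorphically onto compact divisors of bidegree $(k,k)$ in $Q$, and for which $N(-2,0)$, $N(-1,-1)$ and $N(0,-2)$ have no cohomology. They form a strongly integrable pluricomplex manifold. Its complexified tangent space is $H^0(S,N)$, and the $(1,0)$-vectors of the complex structure $J_\zeta$ are the sections divisible by a linear form vanishing at $\zeta$.

\begin{theorem}\label{pluri}
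For all $k\geq1$, $m>0$ and $(S,\xi)\in M_{k,m}$,
$$H^\ast(S,N(-2,0))=H^\ast(S,N(-1,-1))=H^\ast(S,N(0,-2))=0.$$
Consequently $M_{k,m}$ is a strongly integrable pluricomplex manifold of dimension $4k$.
\end{theorem}
\begin{proof}
Let $v'$ be a section of $N(-2,0)$ or of $N(-1,-1)$, and put $v=\zeta_1v'$ or $v=\mu_1v'$, respectively. Then $v\wedge v^\ast=\pm\zeta_1\mu_1\,v'\wedge v'^\ast$, where $v'\wedge v'^\ast$ is a polynomial of bidegree $(k-2,k-2)$. So the left side of \eqref{main} vanishes at $p=(1,0)$, and $v=0$. Every line of either ruling meets $\ol\Delta$, hence is not a component of $S$. Therefore $\zeta_1$ and $\mu_1$ are not zero divisors on $S$, and $v'=0$. The real structure gives $H^0(S,N(0,-2))=0$.

By \eqref{N}, the Euler characteristic of $N(c,d)$ is $2k(c+d+2)$, so the three groups $H^1$ vanish too. Since $N(-1,-1)$ embeds in $N(-1,0)$, $N(0,-1)$ and $N$ with zero-dimensional cokernels, these have no $H^1$ either. Hence the Douady space is smooth of dimension $4k$ at $(S,\xi)$. Its nearby $\tau$-invariant points are spectral data, and they are regular by \S\ref{frame}. Thus $M_{k,m}$ is an open subset of the manifold described above.
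\end{proof}

The assumption $m>0$ cannot be dropped, since massless monopoles do not give a pluricomplex manifold in general \cite{BS1}.

\subsection{The metric}
Consider the Koszul sequence $0\to N(-2,0)\to N(-1,0)^{\oplus2}\to N\to0$ and its conjugate. By Theorem \ref{pluri}, every $X\in H^0(S,N)$ has unique decompositions
$$X=\zeta_0v_0+\zeta_1v_1=\mu_0\hat v_0+\mu_1\hat v_1,$$
with $v_A\in H^0(S,N(-1,0))$ and $\hat v_B\in H^0(S,N(0,-1))$. The polynomial $\sum\zeta_A\mu_B\,(v_A\wedge\hat v_B)$ has bidegree $(k,k)$ and restricts to $X\wedge X=0$ on $S$. We can therefore define a quadratic form $g$ on $H^0(S,N)$ by
\begin{equation}\label{g}
\sum_{A,B}\zeta_A\mu_B\,(v_A\wedge\hat v_B)=g(X,X)\,\psi.
\end{equation}

\begin{theorem}\label{metric}
The form $g$ is a real-analytic Riemannian metric on $M_{k,m}$. It is Hermitian for every $J_\zeta$, and invariant under $PSL(2,\cx)$ and under the circle action $\xi\mapsto e^{i\vartheta}\xi$.
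\end{theorem}
\begin{proof}
The spaces of sections involved form holomorphic vector bundles on the Douady space near $M_{k,m}$, so $g$ is analytic. Invariance is clear from \eqref{g}.

Let $X=X^\ast$ be a nonzero real tangent vector. Then $\hat v_B=-v_B^\ast$. Put $v_p=p_0v_0+p_1v_1$. Evaluating \eqref{g} at $(p,\bar p)$ gives
\begin{equation}\label{gp}
g(X,X)=-\frac{v_p\wedge v_p^\ast}{\psi}(p,\bar p)\qquad\text{for every }p\neq0.
\end{equation}
We can choose $p$ with $v_p\neq0$, and then $g(X,X)>0$ by Theorem \ref{ineq}.

If $X$ is of type $(1,0)$ for some $J_\zeta$, then the left side of \eqref{g} is divisible by a linear form in $\zeta_0,\zeta_1$. As $\psi$ is not, $g(X,X)=0$. Hence $g$ is Hermitian.
\end{proof}

For $k=1$, Remark \ref{one} and \eqref{gp} give the product metric $(2m+1)g_{H^3}+(2m+1)^{-1}d\vartheta^2$ on $H^3\times S^1$.

\subsection{Completeness}
We first show that monopoles cannot degenerate as long as their spectral curves stay away from $\ol\Delta$.

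\begin{proposition}\label{proper}
Let $(S_i,\xi_i)\in M_{k,m}$, and suppose that the equations $\psi_i$ of $S_i$ converge to a polynomial $\psi$ with $\psi(p,\bar p)>0$ for all $p\neq0$. Then a subsequence converges in $M_{k,m}$.
\end{proposition}
\begin{proof}
Let $S=\{\psi=0\}$. Curves near $S$ are finite and flat over the first $\oP^1$, and the direct images of $\sO(n,-n)$ from them form a holomorphic family of rank $k$ bundles on $\oP^1$. Fix a Hermitian metric on this family, and let $C_i$ be the supremum norm of $\xi_i$. By Montel's theorem we may assume that $\xi_i/C_i$ converges to a nonzero $\hat\xi\in H^0(S,\sO(n,-n))$.

For $x\in H^3$, let $e_i^1$ and $e_i^2=(e_i^1)^\ast$ be a unitary basis of $H^0(P_x,\sE_i)$, and write $e_i^l=(a_i^l,b_i^l)$. By \eqref{ab} these polynomials in $\pi$ are bounded. Along a subsequence, depending on $x$, they converge to polynomials $a^l,b^l$ with
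\begin{equation}\label{limits}
|a^l|^2\leq\psi(\bar\mu,\mu),\qquad|b^l|^2\leq\psi(\zeta,\bar\zeta),\qquad a^1b^2-a^2b^1=\psi\quad\text{on }P_x.
\end{equation}

Suppose that $C_i\to\infty$. Dividing the relations $b_i^l=\xi_ia_i^l$ by $C_i$, we get $\hat\xi a^l=0$ on $S\cap P_x$ whenever $P_x\not\subset S$. The curve $S$ has no embedded points and $\hat\xi\neq0$. So there is a point of $S$ near which $S=\{f^q=0\}$, with $df\neq0$, and $\hat\xi$ is $f^{q'}$ times a unit, with $q'<q$. After an isometry of $H^3$, this is the point $\pi=(0,1)$ common to all the curves $P_{(0,y)}$. These curves have distinct tangents there, so they are transversal to $\{f=0\}$ with at most one exception. For a transversal one, $\hat\xi a^l=0$ forces $a^l(0,1)=0$.

Now let $y\to0$. By \eqref{limits}, the polynomials $a^l,b^l$ attached to $x=(0,y)$ converge along a sequence. The limits satisfy $|a^l|\leq\rho|\pi_1|^k$ and $a^l(0,1)=0$, so $a^l=0$. They also satisfy $a^1b^2-a^2b^1=\rho^2\pi_0^k\pi_1^k$, which is a contradiction.

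We may therefore assume that $\xi_i$ converges to a section $\xi$. Then $\xi\xi^\ast=\epsilon$, so $(S,\xi)$ is a spectral datum, and the transition matrices of $\sE_i$ converge to those of $\sE$. It remains to prove regularity. Fix any $x\in H^3$. If $e_i^l$ were unbounded, then after normalisation a subsequence would converge to a nonzero section of $\sE|_{P_x}$. As $a_i^l$ is bounded, this section would lie in the kernel $\sA^{-1}|_{P_x}\simeq\sO(-k)$ of $\sE\to\sA$, which is impossible. So a subsequence of $e_i^1,e_i^2$ converges to sections of $\sE|_{P_x}$ with $e^1\wedge e^2=1$, and $\sE|_{P_x}$ is trivial.
\end{proof}

\begin{theorem}\label{complete}
The metric $g$ is complete.
\end{theorem}
\begin{proof}
Consider a path in $M_{k,m}$ with velocity $X=\sum\zeta_Av_A$, and let $u_A$ be the first component of $v_A$. Then $\dot\psi+\sum\zeta_Au_A$ vanishes on $S$, so it is a constant multiple of $\psi$. By \eqref{gp} and \eqref{main}, the value of $\sum\zeta_Au_A/\psi$ at any $(p,\bar p)$ has modulus at most $g(X,X)^{1/2}$. Hence, for all nonzero $p,p'$,
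$$\Bigl|\frac{\dot\psi}{\psi}(p,\bar p)-\frac{\dot\psi}{\psi}(p',\bar p')\Bigr|\leq2\,g(X,X)^{1/2}.$$
Normalise $\psi$ to be $1$ at a fixed $(p',\bar p')$. Along a path of length at most $R$, each value $\psi(p,\bar p)$ then changes by a factor between $e^{-2R}$ and $e^{2R}$. A polynomial is determined by its values at the points $(p,\bar p)$. So on a ball of radius $R$ the equation $\psi$ stays in a compact set of polynomials which are positive at these points. By Proposition \ref{proper}, the ball is relatively compact.
\end{proof}

\section{Convergence of moduli spaces}

\subsection{The family}
We recall the setting of \cite{BS2}; from now on $\zeta$ also denotes the affine coordinate $\zeta_1/\zeta_0$. There is a holomorphic family of surfaces $\sX\to\cx$, with coordinates $(\zeta,w,t)$. Its fibre $\sX_0$ is $T\oP^1$, and for $t\neq0$ the substitution $\eta=\zeta+tw$ identifies $\sX_t$ with $Q$. The bundles $\sO(c,d)$, $c,d\in\oZ$, extend to $\sX$. There is also a line bundle $\sL$ on $\sX$ which restricts to $\sO(1/t,-1/t)$ for $t\neq0$, and to Hitchin's bundle $L$ for $t=0$. Let $\sZ_k$ be the total space of $\sL^2(k,-k)$ without the zero section, and let $\sD$ be the relative Douady space of $\sZ_k\to\cx$. The real structure $\tau$ and the rotation group $SU(2)$ act on these spaces. Put
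$$\sM_k=M_k\cup\bigcup_{t>0}M_{k,1/t}\ \subset\ \sD^\tau.$$

Formula \eqref{E}, with $\sA=\sL^{-1}(0,k)$ and $\sB=\sL(k,0)$, makes sense for $t=0$ as well. For a point of $M_k$ it gives the twistor bundle of the monopole, which is trivial on all real sections of $T\oP^1$ \cite{Hit1}. We also use that $M_k$ is open in the fibre of $\sD^\tau$ over $0$, and that $H^\ast(S,N(-2))=0$ at each of its points \cite{Nash}, \cite[\S4.6]{BS2}.

\begin{lemma}\label{open}
$\sM_k$ is open in $\sD^\tau\cap\{t\geq0\}$.
\end{lemma}
\begin{proof}
For $t>0$ this was shown in \S\ref{frame}. Take a small compact $SU(2)$-invariant neighbourhood of the orbit of a point of $M_k$, and consider its points with $t>0$. Let $r$ be the distance from the base point in the space of curvature $-t^2$. We claim that $\sE|_{P_x}$ is trivial for $r\geq r_0$, with $r_0$ independent of the datum. The curves $P_x$ with $r\leq r_0$ converge to real sections of $T\oP^1$ as $t\to0$, so the lemma will then follow by semicontinuity.

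After a rotation, $x=(0,y)$ with $y=e^{-tr}$. The curve $P_x$ is then
$$\zeta=-y\lambda,\qquad w=-R\lambda,\qquad\text{where }R=2t^{-1}\sinh(tr)\in[2r,\,2re^{tr}].$$
Over $|\zeta|\leq1$, the curve $S$ has a monic equation of degree $k$ in $w$, and $\xi^{-1}$ is represented, in the standard trivialisation, by a polynomial in $w$ of degree less than $k$. The coefficients of both are uniformly bounded holomorphic functions of $\zeta$. By Rouch\'e's theorem, for large $r$ exactly $k$ points of $S\cap P_x$ lie in a fixed disc in the $w$-plane. Passing to the trivialisation given by $\iota_{0,y}$ multiplies $\xi^{-1}$ by $y^n=e^{-(2+kt)r}$.

A section of $\sE|_{P_x}\otimes\sO(-1)$ is a pair $(a,b)$ of polynomials in $\lambda$ of degree less than $k$, with $a=\xi^{-1}b$ on $S\cap P_x$. Let $\|\cdot\|$ be the Euclidean norm of the coefficients. Hermite interpolation at the above $k$ points bounds the coefficients of $a$, as a polynomial in $w$, by $Ce^{-(2+kt)r}\|b\|$. Hence, with another uniform constant $C$,
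$$\|a\|\leq CR^{k-1}e^{-(2+kt)r}\|b\|\leq C(2r)^{k-1}e^{-2r}\|b\|.$$
The same estimate for the section $(\epsilon b^\ast,a^\ast)$ exchanges $a$ and $b$. So $a=b=0$ for large $r$. As $\sE|_{P_x}$ has degree zero, it is trivial.
\end{proof}

\subsection{The limit of the metrics}
We rewrite \eqref{g} in a form which makes sense at $t=0$. Let $(\eta_0,\eta_1)=(\mu_1,-\mu_0)$, and decompose $X=\eta_0X_0+\eta_1X_1$ with $X_0,X_1\in H^0(S,N(0,-1))$. Then \eqref{g} becomes
$$g(X,X)\,\psi=\eta_0\,(X\wedge X_0)+\eta_1\,(X\wedge X_1),$$
where the brackets are polynomials of bidegree $(k,k-1)$. Restrict to $\zeta=0$, put $\eta_0=1$, divide by $\psi$, and let $\eta\to\infty$. Here $\psi$ has degree exactly $k$ in $\eta$, and $X\wedge X_1=X_0\wedge X_1$ on $S$. We obtain
\begin{equation}\label{residue}
g(X,X)=\sum_{S\cap\{\zeta=0\}}\Res\frac{X_0\wedge X_1}{\psi}\,d\eta=t\sum_{S\cap\{\zeta=0\}}\Res\frac{X_0\wedge X_1}{\psi}\,dw.
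\end{equation}

\begin{theorem}\label{limit}
For every $k\geq1$, the whole family $\sM_k\to[0,\infty)$ is a strongly integrable pluricomplex deformation of $M_k$, in the sense of \cite[\S4.5]{BS2}. The metrics $t^{-1}g$ on $M_{k,1/t}$ extend to a real-analytic family of complete Riemannian metrics on all fibres, Hermitian for every $J_\zeta$. On $M_k$ this metric is a positive constant multiple of the hyperk\"ahler $L^2$-metric.
\end{theorem}
\begin{proof}
The bundles $N(-2,0)$, $N(-1,-1)$ and $N(0,-2)$ have no cohomology at any point of $\sM_k$. This holds by Theorem \ref{pluri} for $t>0$ and by \cite{Nash} for $t=0$. Hence $\sD\to\cx$ is a submersion of manifolds near $\sM_k$, and the sections of $N$, $N(-1,0)$ and $N(0,-1)$ form holomorphic vector bundles there. By Lemma \ref{open}, $\sM_k$ is an analytic manifold with boundary $M_k$, submersive over $[0,\infty)$, and the $J_\zeta$ are analytic on it. The fibres with $t>0$ are strongly integrable pluricomplex manifolds by Theorem \ref{pluri}. The remaining requirements are that the $J_\zeta$ be hypercomplex at $t=0$, and that their first derivative there be a strongly integrable l-hypercomplex structure. These concern only the germ along $M_k$, and they are established in \cite[\S4.6]{BS2}.

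The last sum in \eqref{residue} is holomorphic in $X$ and in the point of $\sD$, also at $t=0$. So $t^{-1}g$ extends analytically. If $S\cap\{\zeta=0\}$ is reduced, let $(w_j,\chi_j)$ be its lifted points, and represent normal vectors there by vectors tangent to $\{\zeta=0\}$. Then $u=\psi_w\,dw$ and $h=d\log\chi-(\log\xi)_w\,dw$, so the sum equals
$$\sum_{j=1}^k(dw_j\wedge d\log\chi_j)(X_0,X_1).$$
At $t=0$ we have $X=X_0+\zeta X_1$. Up to a nonzero constant, $\sum dw_j\wedge d\log\chi_j$ is the twisted symplectic form on the twistor space of $M_k$ \cite{AH}, and the displayed expression is the twistor formula for the hyperk\"ahler metric \cite{HKLR,Nash}. By continuity the two forms are proportional on all of $M_k$. The constant is positive because $g$ is. The other assertions are Theorems \ref{metric} and \ref{complete}, together with the completeness of $M_k$ \cite{AH}.
\end{proof}

In particular, any relatively compact open subset of $M_k$ embeds in $M_{k,m}$ for large $m$, in such a way that $mg$ and the $J_\zeta$ converge smoothly to the hyperk\"ahler structure.

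\begin{remark}\label{FH}
Up to a constant, the first sum in \eqref{residue} is Nash's skew form on $H^0(S,N(0,-1))$, evaluated on $X_0,X_1$. Franchetti and Harland conjectured in \cite{FH1} that their decomposition of the tangent space, their skew forms and their almost complex structures agree with those of \cite{Nash,BS1}. This would make their $L^2$ form a constant multiple of $g$. For $k=2$ and $m=1/2$, however, their form is positive on inversion-symmetric monopoles and is not real on the whole moduli space \cite{FH2}. Since $g$ is real, the conjecture cannot hold in full. We do not decide whether the two families of complex structures agree.
\end{remark}

\end{document}
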